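\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\oo}{\mathcal O}
\newcommand{\pp}{\mathcal P}
\newcommand{\KK}{\mathbf K}
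\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\hhom}{\mathcal H\!\mathit{om}}
\newcommand{\eend}{\mathcal E\!\mathit{nd}}

\begin{document}

\title{Isospectral Hilbert schemes of Coxeter groups\\ and the Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a finite Coxeter group with reflection representation $\h$. Let $I$ be the ideal of the union of the fixed spaces of all reflections in $\h\oplus\h^*$. We prove that the symbolic Rees algebra $\bigoplus_m I^{(m)}$ is Gorenstein. For the symmetric group, the Proj of this algebra is the isospectral Hilbert scheme, so the result extends the geometric form of Haiman's $n!$ theorem to all finite Coxeter groups. We also show that the normalization of any $\Q$-factorial terminalization of $(\h\oplus\h^*)/W$ in the function field of $\h\oplus\h^*$ is Cohen--Macaulay. The structure sheaves of all these varieties are Procesi sheaves, which answers a question of O.~Kivinen.

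The proof is uniform in $W$. In characteristic $p$ we compare $I^{(pm)}$ with an explicit left ideal of the Weyl algebra, whose completion has that of $I^{(m)}$ as a direct summand over the center. The comparison reduces to a dimension count for dihedral groups.
\end{abstract}

\maketitle

\section{The isospectral Hilbert scheme of a Coxeter group}

\subsection{Reminder on Hilbert schemes}
The isospectral Hilbert scheme $Y_n$ is the reduced fiber product of $\mathrm{Hilb}^n(\C^2)$ and $(\C^2)^n$ over $(\C^2)^n/S_n$. Haiman \cite{Ha1} proved that
\begin{equation}\label{haiman}
Y_n=\Proj\ \bigoplus_{m\ge0}\ \bigcap_{i<j}\ (x_i-x_j,\ y_i-y_j)^m
\end{equation}
and that this variety is Gorenstein. Its structure sheaf therefore pushes forward to a vector bundle of rank $n!$ on the Hilbert scheme, the Procesi bundle. The $n!$ theorem and Macdonald positivity follow.

The problem of finding a counterpart for other Weyl groups is discussed in \cite[\S7.2]{Ha2}. One candidate is the isospectral commuting variety of a reductive Lie algebra. Ginzburg \cite{Gi} proved that its normalization is Gorenstein, and Sempliner and Yang \cite{SY} have since shown that the commuting scheme itself is normal and Cohen--Macaulay. For $\mathfrak{gl}_n$, Ginzburg deduced that the normalization of $Y_n$ is Gorenstein. That deduction uses cyclic vectors, so it is confined to type $A$.

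The other candidate is the right hand side of \eqref{haiman}, which makes sense for any reflection group. For Weyl groups it has been studied in \cite{GKO} and \cite{Ki}. It is the subject of this paper.

\subsection{Symbolic Rees algebras}\label{defs}
Let $W\ne1$ be a finite real reflection group acting on a complex vector space $\h$ of dimension $n$, and let $T\subset W$ be the set of reflections. Put $V=\h\oplus\h^*$ and $S=\C[V]$. For $s\in T$, let $\alpha_s\in\h^*$ be an equation of the mirror of $s$. Let $\p_s\subset S$ be the ideal of the codimension two subspace $V^s$. We set $\p_s^e=S$ for $e\le0$.

A {\em multiplicity} is a conjugation invariant function $d:T\to\Z_{\ge0}$. It is {\em positive} if it vanishes nowhere. Integers are viewed as constant multiplicities. The polynomial $\Delta_d=\prod_s\alpha_s^{d_s}$ transforms by a character $\eps_d$ of $W$, with $\eps_d(s)=(-1)^{d_s}$. We write $M^\eps$ for the $\eps$-isotypic part of a $W$-module $M$. For a finite dimensional representation $\tau$ of $W$, put
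\[
I(d)=\bigcap_{s\in T}\p_s^{d_s},\qquad
I_\tau(d)=\{\phi\in\Hom(\tau,S)\mid \phi(\tau)\subset\p_s^{d_s-1},\ \phi(\tau^s)\subset\p_s^{d_s}\ \text{for all } s\in T\}.
\]
Thus $I_{\rm triv}(d)=I(d)$, and $I(m)$ is the $m$th symbolic power of $I=I(1)$.

\begin{defn}
Fix a positive multiplicity $d$, and let $W$ act on a variable $t$ by $\eps_d$. Put
\[
R=\bigoplus_{m\ge0}I(md)\,t^m,\qquad R_\tau=\bigoplus_{m\ge0}I_\tau(md)\,t^m,\qquad C=R^W=\bigoplus_{m\ge 0}C_m\,t^m .
\]
The {\em isospectral Hilbert scheme} of $(W,d)$ is $Y=\Proj R$. We put $X=\Proj C=Y/W$ and write $\rho:Y\to X$ for the quotient map.
\end{defn}

Let $V_r$ be the union of those intersections of subspaces $V^s$ that have codimension $\ge2r$. Let $\fa_r\subset S^W$ be the ideal of $V_r/W$. The subspaces $V^s$ are pairwise disjoint in $V^\circ:=V\smallsetminus V_2$. Since $S$ is normal and $S/\p_s^e$ has no embedded primes, we have
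\begin{equation}\label{hartogs}
I_\tau(e)=\Gamma(V^\circ,I_\tau(e))\quad\text{for any multiplicity } e.
\end{equation}

The preimage $Y^\circ\subset Y$ of $V^\circ$ is the blow-up of the subspaces $V^s$. Let $E_s$ be its exceptional divisors. The reflection $s$ fixes $E_s$ pointwise, and $W$ acts freely outside these divisors. The quotient $X^\circ=Y^\circ/W$ is the crepant resolution of the transversal $A_1$-singularities of $V^\circ/W$. It has one exceptional divisor $D_s$ for each conjugacy class in $T$.

The next result is a standard consequence of the minimal model program. We give the details in \S\ref{mmp}.

\begin{prop}\label{basic}
{\rm(i)} The algebra $C$ is finitely generated and Cohen--Macaulay, of dimension $2n+1$. The algebra $R$ is normal, and each $R_\tau$ is a finite $C$-module.

{\rm(ii)} The fiber of $Y\to V$ over a point outside $V_{r+1}$ has dimension $\le r$. In particular, the preimage of $V_r$ has codimension $\ge r$ both in $Y$ and in $\Spec R$.
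\end{prop}

Thus $Y$ is the normalization of the reduced fiber product $X\times_{V/W}V$.

\subsection{Main results}

\begin{thm}\label{main}
Let $W$ be a finite Coxeter group and $d$ a positive multiplicity.

{\rm(i)} For any representation $\tau$, the $C$-module $R_\tau$ is maximal Cohen--Macaulay. In particular, $R$ is a Cohen--Macaulay normal domain.

{\rm(ii)} The canonical module of $R$ is $\bigoplus_{m\ge1}I(md-1)\,t^m$. In particular, the symbolic Rees algebra
\[
\bigoplus_{m\ge0}\ \bigcap_{s\in T}\p_s^m
\]
is Gorenstein.
\end{thm}

Part (i) is proved in \S\ref{pfmain}, modulo results established in \S\S4--6. Part (ii) and the two results below are proved in \S3.

Following Losev \cite[\S4]{Lo}, a $\C^\times$-equivariant coherent sheaf $\pp$ on $X$ is called a {\em Procesi sheaf} if $\End\pp\cong S\rtimes W$ as graded $S^W$-algebras, $\pp^W\cong\oo_X$, and the sheaf $\eend\,\pp$ is maximal Cohen--Macaulay without higher cohomology.

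\begin{thm}\label{geom}
{\rm(i)} The variety $Y$ is Cohen--Macaulay, and $H^i(Y,\oo_Y(m))=0$ for all $i>0$ and $m\ge0$.

{\rm(ii)} The sheaf of commutative algebras $\pp=\rho_*\oo_Y$ is a Procesi sheaf.

{\rm(iii)} Over the smooth locus of $X$, the variety $Y$ is Gorenstein and $\pp$ is locally free. Its fibers there are Gorenstein algebras of dimension $|W|$ that afford the regular representation.

{\rm(iv)} Every $\Q$-factorial terminalization of $V/W$ is isomorphic to $X$ for a suitable $d$. In particular, so is every projective symplectic resolution.
\end{thm}

\begin{cor}\label{free}
The modules $I_\tau(d)$ are free over $\C[\h]$.
\end{cor}

\begin{rem}[Earlier work]
Procesi bundles on symplectic resolutions of quotient singularities were constructed by Bezrukavnikov and Kaledin \cite{BK}. Procesi sheaves on $\Q$-factorial terminalizations were constructed by Losev \cite{Lo}. For Weyl groups, Boixeda Alvarez and Losev \cite{BL} transferred these sheaves to the partial resolution with equal parameters, and proved vanishing theorems for their twists.

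Those sheaves are obtained by splitting an Azumaya algebra, and the construction gives them no multiplication. Kivinen \cite[\S3]{Ki} left open whether the explicit sheaf $\rho_*\oo_Y$, for $d=1$, is a Procesi sheaf. Theorem \ref{geom}(ii) shows that it is. What is new here is this identification and the resulting statements about $R$ and $Y$, not the existence of Procesi sheaves. Freeness of $I(m)$ for Weyl groups was already accessible through affine Springer fibers, cf.\ \cite{GKO}.

The idea of deforming a Frobenius push-forward to a matrix algebra is due to \cite{BK}; see also \cite{BFG}. We carry it out directly in the Weyl algebra. We use neither Haiman's theorem, nor Hodge modules, nor Cherednik algebras, nor quantizations of $X$. From \cite{Lo} we take only the semismallness of terminalizations.
\end{rem}

\begin{rem}[Limitations]
We do not compare symbolic powers with ordinary powers. So in type $A$ we recover Haiman's theorem only up to normalization, as in \cite{Gi}. We do not assert that $Y$ is Gorenstein over singular points of $X$, since we do not show that $\oo_Y(1)$ is invertible there. Finally, we add nothing to \cite{SY} on the commuting scheme.
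\end{rem}

\section{Left ideals in the Weyl algebra}

\subsection{Definition of the ideals}\label{ideals}
Let $\zeta$ be a primitive root of unity of order $2|W|$. All representations of $W$ are defined over a ring $\Lambda=\Z[\zeta,1/M]$, for a suitable multiple $M$ of $|W|$. If $p\nmid M$ is a prime with $p\equiv1 \pmod{2|W|}$, then there is a homomorphism $\Lambda\to k:=\mathbb F_p$. The formulas of \S\ref{defs} then define $S$, $R_\tau$, $C$, etc.\ over $k$.

\begin{lem}\label{red}
For any sufficiently large prime $p\equiv1\pmod{2|W|}$, the following holds over $k$.

{\rm(i)} The algebra $C$ is finitely generated and Cohen--Macaulay, and each $R_\tau$ is finite over it.

{\rm(ii)} We have $H^2_{\fa_3}(C_m)=0$ for all $m\ge0$.

{\rm(iii)} If all $R_\tau$ are maximal Cohen--Macaulay over $k$, then the same is true over $\C$.
\end{lem}

The proof is in \S\ref{spread}. We fix such a prime, with $p>|T|$. {\em In \S2, \S4 and \S5 we work over $k$.}

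Let $A=k\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra of $\h$. We give it the Bernstein filtration $F_\bullet$, in which $x_i$ and $\partial_i$ have degree one. Thus $\gr A=S=k[x_i,y_i]$. The assignment $x_i\mapsto x_i^p$, $y_i\mapsto\partial_i^p$ is a $W$-equivariant isomorphism of $S$ with the center of $A$. {\em We always view $A$ as an $S$-module in this way.} It is free of rank $p^{2n}$, and an element $f\in S$ acts on $\gr A$ as multiplication by $f^p$.

Fix $s\in T$. The eigenspace decomposition of $\h$ gives $A=A_s\otimes A^s$. Here $A_s=k\langle x,\partial\rangle$ with $x=\alpha_s$, and $A^s$ is the Weyl algebra of the mirror. The algebra $A_s$ acts on $k[x]/(x^p)$. Let $L_s\subset A_s$ be the left ideal that annihilates $1,x^2,x^4,\dots,x^{p-1}$.

\begin{defn}
Put $N_s(0)=A$, and $N_s(r)=\p_s^{r-1}\cdot(L_s\otimes A^s)$ for $r\ge1$. For a multiplicity $e$, put
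\[
N(e)=\bigcap_{s\in T}N_s(e_s).
\]
\end{defn}

This is a $W$-stable left ideal of $A$. Since $\p_sA\subset N_s(1)$, we have $I(e)N(e')\subset N(e+e')$.

\subsection{The Bernstein filtration}

\begin{lem}\label{rankone}
We have $\gr N_s(r)=\p_s^{pr}$ for all $r\ge0$.
\end{lem}

\begin{proof}
We may assume that $A=A_s$. We first show that $L_s\cap F_{p-1}=0$. This space is homogeneous for the grading $\deg x=1$, $\deg\partial=-1$. A homogeneous element of $F_{p-1}$ has the form $x^jf(x\partial)$ or $\partial^jf(x\partial)$, where $f$ is a polynomial of degree at most $c:=\lfloor(p-1-j)/2\rfloor$.

Suppose that such an element lies in $L_s$. In the first case $f$ vanishes at all even integers in $[0,p-1-j]$. In the second case it vanishes at all even integers in $[j,p-1]$. Either way $f$ has $c+1$ distinct roots in $k$, so $f=0$.

Now $\dim F_{p-1}=p(p+1)/2\ge\dim A/L_s$. Hence $A=F_{p-1}\oplus L_s$, and $\gr L_s=(x,y)^p$. For $r\ge1$ we obtain
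\[
\gr N_s(r)\supset(x^p,y^p)^{r-1}(x,y)^p=(x,y)^{pr}.
\]
The inclusions $\p_s^rA\subset N_s(r)\subset\p_s^{r-1}A$ show that $N_s(r)$ has codimension
\[
p^2\binom r2+r\,\frac{p(p+1)}2=\binom{pr+1}2 .
\]
This is also the codimension of $(x,y)^{pr}$.
\end{proof}

It follows that $\gr N(e)\subset I(pe)$. The heart of the paper is the following partial converse, proved in \S\ref{complete}.

\begin{thm}\label{key}
For all $m\ge0$ we have $\gr\big(N(md)^{\eps_{md}}\big)=C_{pm}$.
\end{thm}

We record a reformulation. Give $A/N_s(e_s)$ the quotient filtration, and write $\mathrm{Rees}(-)=\bigoplus_jF_j(-)\,h^j$. Put
\[
K(e)=\coker\Big(S\to\bigoplus_{s\in T}S/\p_s^{e_s}\Big),\qquad
\KK(e)=\coker\Big(\mathrm{Rees}\,A\to\bigoplus_{s\in T}\mathrm{Rees}\big(A/N_s(e_s)\big)\Big).
\]
Then $\KK(e)$ is a finitely generated graded $S[h]$-module, where the generators of $S$ have degree $p$. Rees modules have no $h$-torsion. So Lemma \ref{rankone} and the snake lemma give $W$-equivariant isomorphisms
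\begin{equation}\label{torsion}
\KK(e)/h\KK(e)\cong K(pe),\qquad I(pe)/\gr N(e)\cong\ker\big(h:\KK(e)\to\KK(e)\big).
\end{equation}

\subsection{Splitting at the origin}
Let $U=k[\h]/(x_1^p,\dots,x_n^p)$. This is a module over both $A$ and $W$, and $A/\m A=\End U$, where $\m\subset S$ is the ideal of the origin. Every irreducible representation of $W$ occurs in $k[\h]$ in degree $\le|T|<p$, so it occurs in $U$. A hat will denote the completion of a finite $S$-module at $\m$.

\begin{prop}\label{split}
There is a $W$-equivariant isomorphism of $\wh S$-algebras $\wh A\cong\End U\otimes\wh S$ such that, for all $s$ and $r$,
\begin{equation}\label{matrix}
\wh N_s(r)=\{a\in\End U\otimes \wh S\mid aU\subset U\otimes\wh\p_s^{\,r-1},\ \ aU^s\subset U\otimes\wh\p_s^{\,r}\}.
\end{equation}
In particular, it identifies $\wh N(e)$ with $U\otimes\wh I_U(e)$ for every multiplicity $e$.
\end{prop}

\begin{proof}
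The projection of $U$ to the constants is a $W$-invariant idempotent of $\End U$. The algebra $\wh A^{\,W}$ is finite over a complete local ring and maps onto $(\End U)^W$. So this idempotent lifts to an idempotent $\pi\in\wh A^{\,W}$.

The $\wh S$-module $\wh A\pi$ is free, and its fiber at $\m$ is $U$. Since $p\nmid|W|$, this identification lifts to an equivariant isomorphism $\wh A\pi\cong U\otimes\wh S$. Left multiplication gives an equivariant map $\wh A\to\End U\otimes\wh S$ of free $\wh S$-modules. It is the identity modulo $\m$, hence an isomorphism.

The reflection $s$ acts on $A/\p_sA=\End(k[x]/(x^p))\otimes A^s$ as conjugation by the parity operator $\sigma:x^i\mapsto(-1)^ix^i$. In matrix terms, it acts on $\End U\otimes\wh S/\wh\p_s$ as conjugation by $s|_U$. So the involutions $\sigma$ and $s|_U$ differ by a central element. That element has square $1$ and is congruent to $1$ modulo $\m$, so it equals $1$.

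By definition, $N_s(1)$ consists of the elements $a$ with $a(1+\sigma)=0$ in $A/\p_sA$. This gives \eqref{matrix} for $r=1$. The case $r>1$ follows on multiplying by $\p_s^{r-1}$, and the case $r=0$ is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}\label{pfmain}
Grade $C$ by polynomial degree on $V$. This is a positive grading. Choose a graded Noether normalization $k[\theta]=k[\theta_0,\dots,\theta_{2n}]\subset C$. Consider the filtered $C$-module
\[
B=\bigoplus_{m\ge0}N(md)^{\eps_{md}}.
\]
By Theorem \ref{key}, we have $\gr B=\bigoplus_mC_{pm}$, on which $C$ acts through $p$th powers. This is a direct summand of $C$, viewed as a module over itself through $p$th powers. By Lemma \ref{red}(i), it is a free graded $k[\theta]$-module. Lifting a basis, we see that $B$ is free over $k[\theta]$.

Now put $B'=(U\otimes R_U)^W$. Proposition \ref{split} gives an isomorphism of $C$-modules
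\[
B\otimes_{S^W}\wh S^{\,W}\ \cong\ B'\otimes_{S^W}\wh S^{\,W}.
\]
By flatness, the Koszul homology $H_i(\theta;B')$ vanishes after tensoring with $\wh S^{\,W}$, for all $i>0$. This homology is graded and finite dimensional, so the tensor product does not change it. Thus $B'$ is maximal Cohen--Macaulay.

Since $U$ contains all irreducible representations, the modules $(\tau'\otimes R_\tau)^W$ with $\tau,\tau'$ irreducible are all direct summands of $B'$. Each $R_\tau$ is a direct sum of such modules, so it is maximal Cohen--Macaulay. Lemma \ref{red}(iii) gives the result over $\C$.\qed

\section{Relation to Procesi sheaves}

In this section the ground field is $\C$.

\subsection{The canonical module and cohomology vanishing}\label{canon}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We write sections of $\omega_R$ as multiples of $\mathrm{vol}_V\wedge dt/t$. Near a point of $V^s\cap V^\circ$, the algebra $R$ agrees with a polynomial ring over the span of the monomials $x^ay^bt^m$ with $a,b,m\ge0$ and $a+b\ge md_s$. Here $\p_s=(x,y)$. The canonical module of this semigroup algebra is spanned by the forms
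\[
x^ay^bt^m\,\frac{dx\wedge dy\wedge dt}{xyt},\qquad a,b,m>0,\quad a+b>md_s .
\]
So the asserted formula holds over $V^\circ$. The module $\omega_R$ is reflexive, and the preimage of $V_2$ in $\Spec R$ has codimension $\ge2$. By \eqref{hartogs}, the formula holds everywhere. For $d=1$ it says that $\omega_R=tR$.
\end{proof}

\begin{lem}\label{vanish}
For $m\ge0$, the sheaf $\wt{R_\tau(m)}$ on $X$ is maximal Cohen--Macaulay and has no higher cohomology.
\end{lem}

\begin{proof}
Let $f\in C$ be homogeneous of positive $t$-degree, and let $E$ be the module of sections of our sheaf on the chart $\Spec C_{(f)}$. The algebra $C[f^{-1}]$ is finite over $C_{(f)}[f^{\pm1}]$, and $E[f^{\pm1}]$ is a direct summand of $R_\tau[f^{-1}]$ over the latter algebra. So the first claim follows from Theorem \ref{main}(i).

Let $\mathfrak M\subset C$ and $\m_0\subset C_0$ be the graded maximal ideals, and let $C_+\subset C$ be the part of positive $t$-degree. The only nonzero local cohomology module of $R_\tau$ at $\mathfrak M$ is the graded dual of $\Hom_R(R_\tau,\omega_R)$. A homomorphism $R_\tau\to\omega_R$ of $t$-degree $\le0$ kills $I_\tau(0)$, since $\omega_R$ lives in positive $t$-degrees. But $I_\tau(0)$ generates $R_\tau$ generically, so the homomorphism is zero. Therefore, in each $t$-degree $m\ge0$,
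\[
R\Gamma_{\m_0}\big(R\Gamma_{C_+}(R_\tau)_m\big)=R\Gamma_{\mathfrak M}(R_\tau)_m=0 .
\]
The complex $R\Gamma_{C_+}(R_\tau)_m$ is bounded, with finitely generated graded cohomology over $C_0$. Hence it vanishes, which gives the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{geom} and Corollary \ref{free}}
Part (i) is Lemma \ref{vanish} for trivial $\tau$.

For (ii), put $\pp_\tau=(\tau\otimes\pp)^W$. We claim that
\begin{equation}\label{homs}
\hhom_X(\pp_\tau,\pp)=\wt{R_\tau}.
\end{equation}
Both sides are reflexive subsheaves of the constant sheaf $\Hom(\tau,\C(V))$. By Proposition \ref{basic}(ii), it suffices to compare them on $X^\circ$.

On $Y^\circ$, the element $s$ acts as a reflection in $E_s$. Hence $\rho^*\pp_\tau\subset\tau\otimes\oo_Y$ consists of the sections whose restriction to each $E_s$ lies in $\tau^s$. Its dual consists of the maps $\phi:\tau\to\oo_Y(\sum E_s)$ such that $\phi(\tau^s)$ is regular along $E_s$ for each $s$. This is the sheaf defined by $R_\tau$, so \eqref{homs} follows by adjunction.

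Take $\tau$ to be the regular representation. Then \eqref{homs} and Lemma \ref{vanish} show that $\eend\,\pp$ is maximal Cohen--Macaulay without higher cohomology. Clearly $\pp^W=\oo_X$ and $\Gamma(X,\pp)=S$. There are injective homomorphisms
\[
S\rtimes W\to\End\pp\to\End_{S^W}(S).
\]
The composite is a map of reflexive $S^W$-modules. It is bijective since $W$ acts freely on $V$ in codimension one. This proves (ii).

For (iii), a maximal Cohen--Macaulay sheaf on a smooth variety is locally free. The generic fiber of $\pp$ is the regular representation, hence so is every fiber over the smooth locus. We have $K_Y\sim\sum_sE_s$. The divisor of the function $\Delta_1$ on $Y$ is $\sum_sE_s+\rho^*H$, for a Weil divisor $H$ on $X$. So $K_Y\sim-\rho^*H$ is Cartier over the smooth locus of $X$. Hence $Y$ is Gorenstein there, and so are the fibers of the flat morphism $\rho$.

For (iv), let $X'$ be a $\Q$-factorial terminalization. It agrees with $X^\circ$ over $V^\circ/W$. By semismallness (see \S\ref{mmp}), the $D_s$ are its only exceptional divisors. Since $V/W$ is $\Q$-factorial, $X'$ carries an ample divisor $-\sum a_sD_s$, the sum being over conjugacy classes. Restricting to the exceptional curves in $X^\circ$ shows that all $a_s>0$. The section ring of this divisor is the algebra $C$ for $d=2a$. This proves the theorem.

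Finally, a point of $(0\oplus\h^*)\cap V_r$ varies in a set of dimension $\le n-r$. By Proposition \ref{basic}(ii), the preimage of $0\oplus\h^*$ in $\Spec R$ has dimension $\le n+1$. So the coordinates on $\h$ are part of a system of parameters of $R$. By Theorem \ref{main}(i) they form a regular sequence on $R_\tau$, hence on $I_\tau(d)$. This module is graded and bounded below, so it is free over $\C[\h]$.\qed

\subsection{Trigonometric and elliptic versions}
Let $\Phi$ be the root system of a complex reductive group, with character lattice $P$. Let $\Sigma$ be a connected commutative algebraic group of dimension two, for instance $\C\times\C^\times$, $(\C^\times)^2$ or an abelian surface. Each root $\alpha$ gives a homomorphism from $Z=\Hom(P,\Sigma)$ to $\Sigma$. Let $\mathcal I_\alpha\subset\oo_Z$ be the ideal sheaf of its kernel.

\begin{cor}
The sheaf of algebras $\bigoplus_{m\ge0}\bigcap_{\alpha\in\Phi}\mathcal I_\alpha^m$ is of finite type, and its relative spectrum is Gorenstein.
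\end{cor}

\begin{proof}
The roots that vanish at a point $z\in Z$ form a root subsystem $\Phi_z$. Base change to the formal neighborhood of $z$ and apply the formal exponential map. Our algebra becomes $R\otimes_S\wh S$, for the Weyl group of $\Phi_z$ and $d=1$; if $\Phi_z$ is empty, it becomes $\wh S[t]$. There are finitely many subsystems, so the degrees of generators are bounded independently of $z$. Both claims now follow from Theorem \ref{main} by faithful flatness.
\end{proof}

For $\Sigma=\C\times\C^\times$, this is the algebra that arises from affine Springer fibers in \cite{GKO}.

\section{Dihedral groups}

\subsection{}\label{dihsetup}
We return to $k=\mathbb F_p$. In this section $\dim\h=2$ and $W$ is a dihedral group of order $2\ell$, where $\ell\ge1$ and $p\equiv1\pmod{2\ell}$. Fix a primitive $2\ell$th root of unity $\xi\in k$. Label the reflections as $s_0,\dots,s_{\ell-1}$, and define two-dimensional representations $\tau_j$ by
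\[
\tau_j(s_i)=\begin{pmatrix}0&\xi^{2ij}\\ \xi^{-2ij}&0\end{pmatrix}.
\]
The labelling can be chosen so that $\h=\tau_1$. The sum $\tau_0\oplus\dots\oplus\tau_{\ell-1}$ is the regular representation, and $\tau_0={\rm triv}\oplus\eps$, where $\eps=\eps_1$ is the sign character.

\begin{prop}\label{dihedral}
For any multiplicity $e$ we have $\gr N(e)=I(pe)$. Equivalently, $\KK(e)$ has no $h$-torsion.
\end{prop}

We write $a_+=\max(a,0)$ and
\[
g(r)=\sum_{b\ge1}b\,(r-b)_+=\frac{r^3-r}6 .
\]

\subsection{The commutative count}
Identify $V$ with $\h\oplus\h$, the space of $2\times2$ matrices, and let $Q\in S$ be the determinant. It is anti-invariant and vanishes to order one along each $V^s$. The ring $\bar S=S/(Q)$ is the Segre product $\bigoplus_ak[\h]_a\otimes k[u,v]_a$.

For a homogeneous $f\in k[\h]$, let $\langle f\rangle\subset\bar S$ be the ideal $\bigoplus_a(f\,k[\h])_a\otimes k[u,v]_a$. Then $\langle f\rangle\langle f'\rangle=\langle ff'\rangle$, and the image of $\p_s$ in $\bar S$ is $\langle\alpha_s\rangle$. Since $\prod_s\p_s^{e_s}\subset I(e)$, we conclude that
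\begin{equation}\label{image}
\text{the image of } I(e) \text{ in } \bar S \text{ equals }\ \bigcap_s\langle\alpha_s^{e_s}\rangle=\langle\Delta_e\rangle .
\end{equation}

\begin{lem}\label{comm}
{\rm(i)} For any multiplicity $e$ we have $I(e+1)=I(e)\cdot I(1)^\eps$.

{\rm(ii)} For any integer $r\ge0$ we have $\dim K(r)=g(\ell)\,(1^3+2^3+\dots+r^3)$.
\end{lem}

\begin{proof}
The ideal $\langle\Delta_1\rangle$ is generated by anti-invariants, and these lift to $I(1)^\eps$ by averaging. So the two sides of (i) have the same image in $\bar S$. Also $I(e+1)\cap QS=Q\,I(e)$ and $Q\in I(1)^\eps$. This proves (i).

For $r\ge1$, multiplication by $Q$ gives exact sequences
\[
0\to S/\p_s^{r-1}\to S/\p_s^r\to\bar S/\langle\alpha_s^r\rangle\to0.
\]
By \eqref{image} and the snake lemma, we get an exact sequence
\[
0\to K(r-1)\to K(r)\to\coker\Big(\bar S/\langle\Delta_r\rangle\hookrightarrow\bigoplus_s\bar S/\langle\alpha_s^r\rangle\Big)\to0 .
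\]
In degree $b-1$, the last term has dimension
\[
b\,\big(\ell\min(b,r)-\min(b,\ell r)\big)=b\,(\ell r-b)_+-\ell\,b\,(r-b)_+ .
\]
The sum over $b$ is $g(\ell r)-\ell g(r)=r^3g(\ell)$, and (ii) follows.
\end{proof}

\subsection{The noncommutative count}
For a representation $\tau$, put
\[
\kappa(\tau)=\dim\coker\Big(\Hom(\tau,S)\to\bigoplus_s\Hom(\tau^s,S/\p_s)\Big).
\]
This number is additive in $\tau$.

\begin{lem}\label{noncomm}
We have $\kappa(U)=g(\ell)\,(p+1)^2/4$.
\end{lem}

\begin{proof}
Let $0\le j<\ell$. The map defining $\kappa(\tau_j)$ factors through $\Hom(\tau_j,\bar S)$. The line $\tau_j^{s_i}$ is spanned by $(\xi^{ij},\xi^{-ij})$, and the mirror of $s_i$ is spanned by $(\xi^i,\xi^{-i})$. So in degree $a$ the cokernel is the tensor product of $k[u,v]_a$ with the quotient of $k^\ell$ by the vectors
\[
\big(\xi^{\,i(\pm j+a-2c)}\big)_{0\le i<\ell},\qquad 0\le c\le a .
\]
Rescale the $i$th coordinate by $\xi^{-i(j+a)}$. These vectors become the characters $i\mapsto\xi^{-2ic}$ of $\Z/\ell$, with $c\in[0,a]\cup[j,j+a]$. The number of residues modulo $\ell$ missed by the two intervals is $(j-a-1)_++(\ell-j-a-1)_+$. Therefore
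\[
\kappa(\tau_j)=g(j)+g(\ell-j).
\]
Clearly $\kappa(\eps)=0$, so $\kappa({\rm triv})=g(\ell)$. Since $g(j)=\binom{j+1}3$, summing over $j$ gives
\[
\kappa({\rm reg})=2\binom{\ell+1}4+\binom{\ell+1}3=\frac\ell2\,g(\ell).
\]

The Brauer character of $U$ at $w$ is $\prod_\lambda(1+\lambda+\dots+\lambda^{p-1})$, the product over the lifted eigenvalues of $w$ on $\h^*$. As $\lambda^p=\lambda$, this equals $p^{\dim\h^w}$. Hence
\[
[U]=[{\rm triv}]+\frac{p-1}2\big([{\rm triv}]-[\eps]\big)+\frac{p^2-1}{2\ell}\,[{\rm reg}].
\]
So $\kappa(U)=g(\ell)\big(1+\frac{p-1}2+\frac{p^2-1}4\big)=g(\ell)(p+1)^2/4$.
\end{proof}

\subsection{Proof of Proposition \ref{dihedral}}
First let $e=1$. By \eqref{torsion} and Lemma \ref{comm}(ii), the graded $k[h]$-module $\KK(1)$ is generated by
\[
\dim K(p)=g(\ell)\,(1^3+\dots+p^3)=g(\ell)\,\frac{p^2(p+1)^2}4
\]
elements. Its fiber at $h=1$ is the cokernel of $A\to\bigoplus_sA/N_s(1)$. By Proposition \ref{split} and Lemma \ref{noncomm}, the completion of this cokernel at $\m$ has dimension
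\[
\dim U\cdot\kappa(U)=g(\ell)\,\frac{p^2(p+1)^2}4 .
\]
So the rank of $\KK(1)$ is at least the number of its generators. Thus $\KK(1)$ is free, and $\gr N(1)=I(p)$.

Next we claim that, for any multiplicity $e$,
\begin{equation}\label{mult}
N(e)\cdot N(1)^\eps\subset N(e+1).
\end{equation}
Fix $s$. The module $A/N_s(r)$ is an iterated extension of free $S/\p_s$-modules, so it embeds in its completion. We may therefore use \eqref{matrix}. Write matrices in block form for the decomposition $U=U^s\oplus U^{-s}$ into the $(+1)$- and $(-1)$-eigenspaces, and put $\q=\wh\p_s$.

If $b\in N(1)^\eps$, then the entries of the diagonal blocks of $b$ are odd under $s$, and the other entries are even. An odd function lies in $\q$, and an even function in $\q$ lies in $\q^2$. So for $a\in N(e)$ we have
\[
a\in\begin{pmatrix}\q^{e_s}&\q^{e_s-1}\\ \q^{e_s}&\q^{e_s-1}\end{pmatrix},\qquad
b\in\begin{pmatrix}\q&\wh S\\ \q^2&\q\end{pmatrix},\qquad
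ab\in\begin{pmatrix}\q^{e_s+1}&\q^{e_s}\\ \q^{e_s+1}&\q^{e_s}\end{pmatrix}.
\]
This proves \eqref{mult}.

Suppose that the proposition holds for $e$. Then \eqref{mult} and Lemma \ref{comm}(i) give
\[
\gr N(e+1)\ \supset\ I(pe)\cdot I(p)^\eps\ \supset\ I(pe)\cdot\big(I(1)^\eps\big)^p=I(pe+p).
\]
So it holds for $e+1$, and we may assume that $e$ vanishes somewhere. The case $e=0$ is trivial. Otherwise $\ell$ is even, and the support of $e$ is the set of reflections of a dihedral subgroup of order $\ell$. We conclude by induction on $\ell$.\qed

\section{Completing the proof of Theorem \ref{key}}\label{complete}

\subsection{}
Let $W$ be arbitrary again. Fix $m\ge0$, and put $e=md$ and $\eps=\eps_e$. Since $p$ is odd, $\eps=\eps_{pe}$. Write $\fa=\fa_3$ and $\KK=\KK(e)^\eps$. This is a finitely generated graded module over $S^W[h]$. By \eqref{torsion}, we must show that it has no $h$-torsion.

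\begin{lem}\label{outside}
The $h$-torsion of $\KK(e)$ is supported over $V_3$.
\end{lem}

\begin{proof}
Let $v$ be a point of $\Spec S$ outside $V_3$. Let $W'$ be the subgroup generated by the reflections $s$ with $v\in V^s$. These are all the reflections of $W'$, and $W'$ has rank at most two.

The $S$-module $\mathrm{Rees}(A/N_s(e_s))$ is supported on $V^s$. So the localization of $\KK(e)$ at $v$ agrees with that of the analogous module $\KK'$ for $W'$.

If $W'$ has rank at most one, then $\KK'=0$. Otherwise write $\h=\h'\oplus\h^{W'}$ as a $W'$-module. Then $\KK'$ is the tensor product, over $k[h]$, of the module for the dihedral pair $(W',\h')$ with the Rees algebra of the Weyl algebra of $\h^{W'}$. It has no $h$-torsion by Proposition \ref{dihedral}.
\end{proof}

\begin{lem}\label{inside}
We have $H^0_\fa(\KK/h\KK)=0$.
\end{lem}

\begin{proof}
By \eqref{torsion}, we have $\KK/h\KK=K(pe)^\eps$. Here $S^W$ acts through $p$th powers, which does not affect local cohomology. There is an exact sequence
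\[
0\to C_{pm}\to S^\eps\to\Big(\bigoplus_sS/\p_s^{pe_s}\Big)^\eps\to K(pe)^\eps\to0 .
\]
The set $V_3$ has codimension $\ge6$ in $V$, and the modules $S/\p_s^{pe_s}$ are zero or Cohen--Macaulay of codimension two. So the two middle terms have $\fa$-depth at least four. Hence $H^0_\fa(K(pe)^\eps)\cong H^2_\fa(C_{pm})$, which vanishes by Lemma \ref{red}(ii).
\end{proof}

\subsection{}
Put $G=H^0_\fa(\KK)$. The quotient $\KK/G$ has no $\fa$-torsion. By Lemma \ref{outside}, its $h$-torsion is supported over $V_3/W$, and is therefore zero. It follows that $G/hG$ embeds in $\KK/h\KK$. Lemma \ref{inside} now gives $G=hG$. Since $G$ is graded and bounded below, $G=0$. Thus $\KK$ has no $h$-torsion, and Theorem \ref{key} is proved.\qed

\section{Some technical results}

\subsection{Proof of Proposition \ref{basic}}\label{mmp}
We work over $\C$ and use the following known facts.

\begin{enumerate}
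\item[(a)] Let $Z$ be a quasi-projective klt variety. Any finite set of exceptional divisorial valuations of discrepancy $\le0$ is the set of exceptional divisors of a projective birational morphism $Z'\to Z$ with $Z'$ $\Q$-factorial \cite[Corollary 1.4.3]{BCHM}. In particular, $\Q$-factorial terminalizations exist.
\item[(b)] Let $(Z,\Theta)$ be a klt pair with rational coefficients, projective and birational over an affine variety. Its log canonical ring is finitely generated, and the Proj of that ring is the log canonical model \cite[Theorem 1.2]{BCHM}.
\item[(c)] Let $L$ be a $\Q$-Cartier Weil divisor on a klt variety $Z$. Then $\oo_Z(L)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. If $Z$ is projective and birational over an affine variety and $L-K_Z$ is relatively nef, then $H^i(Z,\oo_Z(L))=0$ for $i>0$ \cite[Theorem 1-2-5, Remark 1-2-6]{KMM}.
\item[(d)] A $\Q$-factorial terminalization of $V/W$ is semismall \cite[Lemma 2.3]{Lo}.
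\end{enumerate}

The variety $V/W$ is klt with trivial canonical class, and the divisors $D_s$ have discrepancy zero. Let $X'\to V/W$ be the model given by (a) for these divisors. It is klt, with $K_{X'}\sim0$.

The map $V\to V/W$ is \'etale in codimension one. So the divisor of $\Delta_d$ is the pull-back of a Weil divisor on $V/W$. Let $L$ be the strict transform of the latter on $X'$. The polynomial $\Delta_d$ vanishes to order exactly $d_s$ along $V^s$. Consequently
\[
C_m=\Delta_d^m\cdot H^0(X',\oo(mL)).
\]

For small rational $\delta>0$ the pair $(X',\delta L)$ is klt. By (b), a Veronese subalgebra of the domain $C$ is finitely generated, hence so is $C$. Moreover $X$ is the log canonical model of this pair. It contains $X^\circ$ and has no divisors other than those of $X'$. So $X$ is klt, $K_X\sim0$, and the transform of $L$ on $X$ is an ample $\Q$-Cartier divisor with section ring $C$. We denote it by $L$ again.

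Let $\mathfrak M$, $\m_0$ and $C_+$ be as in \S\ref{canon}. For each $m\in\Z$ there is a triangle
\[
R\Gamma_{C_+}(C)_m\to C_m\to R\Gamma(X,\oo(mL)).
\]
If $m\ge0$, the first term vanishes by (c), so $H^\bullet_{\mathfrak M}(C)_m=0$. If $m<0$, then $C_m=0$, so $H^i_{\mathfrak M}(C)_m=H^{i-1}_F(X,\oo(mL))$, where $F$ is the fiber over the origin. Since $\oo(mL)$ is Cohen--Macaulay and $K_X\sim0$, this group is dual to $H^{2n+1-i}(X,\oo(-mL))$. By (c) it vanishes for $i\le2n$. Hence $C$ is Cohen--Macaulay.

The domain $R$ is normal, being an intersection of Rees algebras of powers of linear ideals. So it is the integral closure of $C=R^W$ in a finite field extension, and it is finite over $C$. Since $\Delta_1R_\tau\subset\Hom(\tau,R)$, the module $R_\tau$ is finite as well. This proves (i).

A $\Q$-factorial terminalization of $X$ is also one of $V/W$. By (d), $\dim F\le n$. For any $v\in V$, the stabilizer $W_v$ is generated by reflections. Localizing at $v$ identifies the fiber of $Y$ over $v$ with the fiber over the origin for $W_v$ acting on $\h/\h^{W_v}$. If $v\notin V_{r+1}$, the latter space has dimension $\le r$. This proves (ii).\qed

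\subsection{Proof of Lemma \ref{red}}\label{spread}
It suffices to consider the finitely many irreducible $\tau$. All our objects are defined over $\Q(\zeta)$. Over this field, choose a homogeneous system of parameters $\theta$ of $C$, and finite generating sets $a_2$ and $a_3$ of the ideals $\fa_2$ and $\fa_3$. In characteristic zero we know the following.
\begin{itemize}
\item The sequence $\theta$ is regular on $C$.
\item The $\fa_3$-depth of $C$ is at least three, by Proposition \ref{basic}.
\item The $\fa_2$-depth of $R_\tau$ is at least two, by \eqref{hartogs}.
\end{itemize}
Each of these is a vanishing statement for a Koszul complex of finite $C$-modules.

Enlarge the integer $M$ of \S\ref{ideals} so that $\theta$, $a_2$, $a_3$ are defined over $\Lambda$, and so that $a_r$ cuts out $V_r$ in every fiber. Enlarging it further, choose $W$-stable graded models $R_\Lambda$ and $R_{\tau,\Lambda}$ that are finite over $\Lambda[\theta]$.

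Over $V^\circ_\Lambda$ the subspaces $V^s$ are disjoint. There the formula of \S\ref{defs} defines a finitely generated algebra and finite modules over it, and these commute with base change. So we may assume that our models are given by that formula over $V^\circ_\Lambda$.

By generic freeness, we may also assume that the models and their Koszul homology with respect to $\theta$, $a_2$, $a_3$ are flat over $\Lambda$. This homology then commutes with base change to $k$.

In particular, $R_{\tau,\Lambda}\otimes k$ has $\fa_2$-depth at least two, so it equals its module of sections over $V^\circ_k$. By \eqref{hartogs}, it is therefore the module $R_\tau$ defined directly over $k$. Taking $W$-invariants also commutes with base change. Parts (i) and (ii) now follow from the first two items above. Part (iii) follows because the $\Lambda$-flat modules $H_i(\theta;R_{\tau,\Lambda})$ are finite over $\Lambda$, so they vanish as soon as one fiber does.\qed

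\end{document}
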